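\documentclass[oneside,12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\newtheorem{cor}{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\Tor}{\mathrm{Tor}}

\title[]{Groups of geometric dimension two and the projective class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely generated projective module over the integral group ring of a group with a two-dimensional classifying space is stably free, and that the negative $K$-groups of such a ring vanish. We also show that, in characteristic zero, the group algebra of a locally indicable group of cohomological dimension two with vanishing second $L^2$-Betti number is coherent.
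\end{abstract}

\maketitle

\section{Introduction}

Throughout, rings have a unit but need not be commutative, and modules are left modules unless we say otherwise. A finitely generated projective module is called stably free if it becomes free after adding a finitely generated free module. The reduced projective class group $\widetilde{K}_0(\Z[G])$ of a group $G$ vanishes precisely when all finitely generated projective $\Z[G]$-modules are stably free, and it is the group in which Wall's finiteness obstruction \cite{Wall} takes its values. An old conjecture, now part of the Farrell--Jones conjecture, predicts that $\widetilde{K}_0(\Z[G])$ and the negative $K$-groups of $\Z[G]$ are zero whenever $G$ is torsion-free (see \cite{LR} for a survey).

The vanishing of $\widetilde{K}_0(\Z[G])$ was proved for free groups by Bass \cite{BassFree}, and by Waldhausen \cite{Wald} for a class of groups built from amalgams and HNN-extensions, which contains the torsion-free one-relator groups. It also holds for torsion-free hyperbolic and $\mathrm{CAT}(0)$ groups, by \cite{BLR} and \cite{BL}. These proofs depend on a hierarchy of splittings or on non-positive curvature. In another direction, the Hattori--Stallings trace of a projective module is known to take the predicted value for groups of cohomological dimension two, by a theorem of Eckmann \cite{Eckmann}, and a recent preprint \cite{OAIBass} proves this for all groups. However, the trace is not known to determine the class of a module in $K_0$.

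A group has geometric dimension at most two if it has a classifying space of dimension at most two, which we do not require to be finite. Groups of geometric dimension one are free, but dimension two already allows very wild behaviour. For example, a finite aspherical $2$-complex can have a fundamental group with unsolvable word problem \cite{CM}, and every finitely generated group with an aspherical recursive presentation embeds in the fundamental group of such a complex \cite{Sapir}. To our knowledge, the following question has remained open even for finite complexes.

\begin{question}
Let $G$ be a group of geometric dimension at most two. Is every finitely generated projective $\Z[G]$-module stably free?
\end{question}

We answer this question by an argument that resembles one of Degrijse \cite{Degrijse}. He showed that an amenable group of cohomological dimension $n$ and of type $FP_{n-1}$ is of type $FP$, provided that its integral group ring is a domain. His proof maps the coefficients into a localisation, where the top-dimensional cohomology vanishes, and uses the finiteness hypothesis only to control a direct limit in the degree below. Our proof has a similar shape, except that the group ring is now the result of the localisation. The objects we localise are coefficient systems on a $2$-complex, and the maps we invert are their face maps. \\

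Our first result produces resolutions of a special form. The finiteness conditions in its statement are recalled in Section 2. An action on a simplicial complex is called admissible if the stabiliser $G_\sigma$ of each simplex $\sigma$ fixes $\sigma$ pointwise.

\begin{thma}
Let $k$ be a ring and let $G$ act admissibly on a contractible simplicial complex of dimension at most two. Assume that $k[G_\sigma]$ is left Noetherian for every simplex $\sigma$. Then every $k[G]$-module $M$ of type $FP_2$ fits into an exact sequence
\[ 0\rightarrow C_2\rightarrow C_1\rightarrow C_0\rightarrow M\rightarrow 0, \]
where $C_i$ is a finite direct sum of modules $k[G]\otimes_{k[G_\sigma]}V$ with $\sigma$ an $i$-simplex and $V$ a finitely generated $k[G_\sigma]$-module. In particular, $M$ is of type $FP_\infty$.
\end{thma}

One cannot replace $FP_2$ by $FP_1$ here. Indeed, the kernel of the homomorphism $F_2\times F_2\rightarrow \Z$ that sends the four standard generators to $1$ acts freely on a product of two trees, and it is finitely generated but not of type $FP_2$ (see \cite{Bieri}). \\

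Call a ring regular if it is left Noetherian and all its finitely generated modules have finite projective dimension. Fields and $\Z$ are examples. Applying Theorem A to a projective module gives a positive answer to the question above.

\begin{thmb}
Let $G$ be a group of geometric dimension at most two and let $k$ be a regular ring. Then the natural map $K_0(k)\rightarrow K_0(k[G])$ is an isomorphism, and $K_{-i}(k[G])=0$ for all $i\geq 1$. In particular, every finitely generated projective $\Z[G]$-module is stably free.
\end{thmb}

It is natural to ask when the hypothesis $FP_2$ in Theorem A holds for all finitely presented modules, that is, when $k[G]$ is left coherent. Jaikin-Zapirain and Linton \cite{JL} proved that a locally indicable group of cohomological dimension two with vanishing second $L^2$-Betti number is homologically coherent. They obtained coherence of the group algebra in characteristic zero for one-relator groups and for fundamental groups of finite reducible $2$-complexes without proper powers. Fisher, Linton and S\'anchez-Peralta \cite{FLS} have since studied coherence for two-dimensional virtually RFRS groups. Our third theorem needs neither a special presentation nor a residual property. Here the localisation is a division ring containing the group algebra, as in \cite{Degrijse} and \cite{JL}.

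\begin{thmc}
Let $K$ be a field of characteristic zero and let $G$ be a locally indicable group of cohomological dimension $n\geq 1$ with $b_n^{(2)}(G)=0$. Then every $K[G]$-module of type $FP_{n-1}$ is of type $FP$. In particular, $K[G]$ is coherent if $n=2$. If moreover $G$ has geometric dimension two, then every finitely presented $K[G]$-module is of type $FL$.
\end{thmc}

Theorem B has the following topological consequence. Its second half settles, for groups of geometric dimension two, Serre's question whether type $FP$ implies type $FL$.

\begin{cor}
Let $G$ be a group of geometric dimension at most two. Every finitely dominated connected CW-complex with fundamental group $G$ is homotopy equivalent to a finite complex. If $G$ is of type $FP_2$ then it is of type $FL$, and if $G$ is finitely presented then it has a finite classifying space.
\end{cor}

Since Theorem A allows non-trivial stabilisers, it also applies to groups with torsion. The next corollary is an analogue of Moody's induction theorem for polycyclic-by-finite groups \cite{Moody}.

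\begin{cor}
Let $G$ act admissibly with finite stabilisers on a contractible simplicial complex of dimension at most two, and let $K$ be a field of characteristic zero. Then $K_0(K[G])$ is generated by the classes of modules induced from finite subgroups, and $K_{-i}(K[G])=0$ for all $i\geq 1$.
\end{cor}

The last corollary can be compared with \cite[Theorem C]{Degrijse}, which concerns actions on acyclic complexes with amenable stabilisers. It involves no assumption on zero divisors or on the cohomological dimension.

\begin{cor}
Let $G$ act admissibly with polycyclic-by-finite stabilisers on a contractible simplicial complex of dimension at most two. Then every subgroup of $G$ of type $FP_2$ is of type $FP_\infty$.
\end{cor}

Several earlier ideas enter the proof of Theorem A. Resolving a module by the chain complex of a coefficient system is what Waldhausen \cite{Wald} does on trees and what Schneider and Stuhler \cite{SS} do on buildings. Lemma \ref{lemma: exhaust} is a linear version of Stallings' folding \cite{Stallings}. Lemma \ref{lemma: top} plays the part of the tower argument of Papakyriakopoulos, in the form used for $2$-complexes by Howie \cite{Howie} and Gersten \cite{Gersten}.

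We do not prove that the Whitehead group of $G$ vanishes. Nor does Theorem B cover all groups of cohomological dimension two, a class which is strictly larger according to \cite{OAIEG}.

\section{Finiteness conditions}

We collect here the facts about finiteness conditions that we need. Proofs of the standard ones can be found in \cite[Chapter I]{Bieri} and \cite[Chapter VIII]{Brown}.

Let $R$ be a ring. An $R$-module is of type $FP_n$ if it has a projective resolution whose terms in degrees $0,\ldots,n$ are finitely generated, and of type $FP_\infty$ if this holds for all $n$. Thus $FP_0$ means finitely generated and $FP_1$ means finitely presented. A module is of type $FP$, respectively $FL$, if it has a resolution of finite length by finitely generated projective, respectively free, modules. A group $G$ has one of these properties if the trivial $\Z[G]$-module $\Z$ has it. Given an exact sequence $0\rightarrow A\rightarrow B\rightarrow C\rightarrow 0$, the following hold.
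\begin{enumerate}[(i)]
\item If $B$ is of type $FP_n$ and $C$ is of type $FP_{n+1}$, then $A$ is of type $FP_n$.
\item If $A$ and $B$ are both of type $FP_\infty$, or both of type $FP$, then so is $C$.
\end{enumerate}
A module $M$ of type $FP$ has a class $[M]\in K_0(R)$, namely the alternating sum of the terms of a finite projective resolution, and this class is additive on short exact sequences. If all finitely generated projective $R$-modules are stably free, then $FP$ and $FL$ are equivalent.

For a subgroup $H$ of $G$, the ring $k[G]$ is free as a right $k[H]$-module. Hence induction from $k[H]$ to $k[G]$ is exact and faithful, and it preserves all the conditions above. A $k[H]$-module is of type $FP_n$ if and only if the induced module is. Since $k[G]J\cap k[H]=J$ for every left ideal $J$ of $k[H]$, the ring $k[H]$ is left Noetherian whenever $k[G]$ is. \\

The first lemma is reminiscent of the direct limit criterion used in \cite{Degrijse}. It is the only point in the proof of Theorem A where the full hypothesis $FP_2$ is needed.

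\begin{lemma}\label{lemma: limit}
Let $C^0_\ast\rightarrow C^1_\ast\rightarrow C^2_\ast\rightarrow\cdots$ be a sequence of chain complexes of $R$-modules concentrated in non-negative degrees. Assume that $C^0_0$ and $C^0_1$ are finitely presented and that $\Ho_0(C^0_\ast)$ is of type $FP_2$. If all the maps are surjective on $\Ho_1$ and $\Ho_1(\varinjlim C^j_\ast)=0$, then $\Ho_1(C^j_\ast)=0$ for all large $j$.
\end{lemma}

\begin{proof}
By (i), the image of $C^0_1\rightarrow C^0_0$ is finitely presented, so the kernel of this map is finitely generated. Hence $\Ho_1(C^0_\ast)$ is finitely generated. Homology commutes with direct limits, so each of its generators maps to zero in $\Ho_1(C^j_\ast)$ for all large $j$. For such $j$, the surjection $\Ho_1(C^0_\ast)\rightarrow \Ho_1(C^j_\ast)$ is the zero map.
\end{proof}

The second lemma is needed only for Theorem C. It is well known, and is also the basis of the approach in \cite{JL}.

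\begin{lemma}\label{lemma: rank}
Let $R$ be a subring of a division ring $D$ and let $P$ be a projective $R$-module. If $D\otimes_R P$ has finite dimension over $D$, then $P$ is finitely generated.
\end{lemma}

\begin{proof}
Write $P$ as a direct summand of a free module $F$ with a chosen basis. Pick $p_1,\ldots,p_s\in P$ that span $D\otimes_RP$. These elements involve only finitely many basis vectors, which span a finitely generated free submodule $F'$ of $F$. Any other coordinate function $P\rightarrow R$ extends to a linear map $D\otimes_RP\rightarrow D$ that vanishes on all the $p_j$, and is therefore zero. So $P$ is contained in $F'$, and the projection $F\rightarrow P$ maps $F'$ onto $P$.
\end{proof}

\section{Localisation of coefficients}

This section describes the two localisations that we use, beginning with the one for Theorem A. Until the end of Lemma \ref{lemma: exhaust}, we fix a ring $k$ and an admissible action of a group $G$ on a contractible simplicial complex $X$ of dimension at most two. By admissibility we may orient the simplices of $X$ in a $G$-invariant way.

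A \emph{coefficient system} $\cF$ on $X$, or \emph{system} for short, consists of a $k$-module $\cF_\sigma$ for each simplex $\sigma$, together with $k$-linear maps
\[ \cF_\sigma\rightarrow\cF_\tau:x\mapsto x|_\tau \quad (\tau\subseteq\sigma) \qquad\mbox{and}\qquad \cF_\sigma\rightarrow\cF_{g\sigma}:x\mapsto gx \quad (g\in G). \]
The maps of the first kind are called face maps. We require that they be functorial for inclusions of simplices, that the maps of the second kind define an action of $G$ on $\bigoplus_\sigma\cF_\sigma$, and that $(gx)|_{g\tau}=g(x|_\tau)$. Systems form an abelian category in which kernels, cokernels and direct limits are computed simplex by simplex.

The chain complex $C_\ast(\cF)$ has terms
\[ C_i(\cF)=\bigoplus_{\dim\sigma=i}\cF_\sigma\ \cong\ \bigoplus_{\sigma\in\Delta_i}k[G]\otimes_{k[G_\sigma]}\cF_\sigma, \]
where $\Delta_i$ contains one simplex from each orbit of $i$-simplices. Its differential is the usual signed sum of face maps. This is a complex of $k[G]$-modules in degrees $0$, $1$ and $2$, and we write $\Ho_\ast(\cF)$ for its homology. The functor $C_\ast$ is exact and commutes with direct limits. In particular, $\Ho_0$ is right exact.

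We call $\cF$ \emph{finite} if each $\cF_\sigma$ is a finitely generated $k[G_\sigma]$-module and $\cF_\sigma=0$ outside finitely many orbits. Quotients and finite direct sums of finite systems are finite. \\

We need two kinds of examples. First, a $k[G]$-module $N$ determines a constant system $\underline{N}$, with $\underline{N}_\sigma=N$ and with identity face maps. Since $X$ is acyclic, the complex $C_\ast(\underline{N})=C_\ast(X)\otimes_\Z N$ has homology $N$ in degree zero and no other homology.

Second, for a simplex $\sigma$, let $\cP^\sigma$ be the system in which $\cP^\sigma_\rho$ is the free $k$-module on the set $\{g\in G \mid \rho\subseteq g\sigma\}$. The face maps are the inclusions and $G$ acts by left multiplication. This set is a finite union of right cosets of $G_\rho$, and it is empty unless $\rho$ lies in the orbit of a face of $\sigma$. So $\cP^\sigma$ is finite. For every system $\cF$ and every $x\in\cF_\sigma$, the formula $g\mapsto (gx)|_\rho$ defines a morphism $\cP^\sigma\rightarrow\cF$ that sends $1\in\cP^\sigma_\sigma$ to $x$. Its image is the subsystem generated by $x$. If $\overline{\sigma}$ denotes the subcomplex formed by $\sigma$ and its faces, then
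\[ C_\ast(\cP^\sigma)\cong k[G]\otimes_\Z C_\ast(\overline{\sigma}). \]
Hence $\Ho_0(\cP^\sigma)\cong k[G]$. For a face $\tau$ of $\sigma$, the system $\cP^\tau$ is a subsystem of $\cP^\sigma$, and
\begin{equation}\label{eq: acyclic}
\Ho_\ast(\cP^\sigma/\cP^\tau)\cong k[G]\otimes_\Z\Ho_\ast(\overline{\sigma},\overline{\tau})=0.
\end{equation}

Every system maps naturally to a constant one. Given $x\in\cF_\sigma$, let $\lambda_\cF(x)\in\Ho_0(\cF)$ be the class of $x|_v$, where $v$ is a vertex of $\sigma$. This does not depend on $v$, because two distinct vertices $v,w$ of $\sigma$ span an edge $e$, and the boundary of $x|_e$ is $\pm(x|_v-x|_w)$. We obtain a morphism
\[ \lambda_\cF:\cF\rightarrow\underline{\Ho_0(\cF)}, \]
which we call the \emph{localisation map}. Note that if $\cF$ is generated by a family of elements $x_j$, then the $k[G]$-module $\Ho_0(\cF)$ is generated by the elements $\lambda_\cF(x_j)$. The name is explained by the following lemma.

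\begin{lemma}\label{lemma: local}
If all face maps of $\cF$ are bijective, then $\lambda_\cF$ is an isomorphism. In particular, $\Ho_1(\cF)=0$.
\end{lemma}

\begin{proof}
Forget the action of $G$. Then $\cF$ is a local system of $k$-modules on $X$, and it is isomorphic to a constant one because $X$ is simply connected. For a constant system the statement is clear.
\end{proof}

Call a system $\cE$ \emph{torsion} if $\Ho_0(\cE)=0$, and call $\cF$ \emph{torsion-free} if it has no non-zero torsion subsystem. Since $\Ho_0$ is right exact and commutes with direct sums, the class of torsion systems is closed under direct sums, quotients and extensions. It follows that every system $\cF$ has a largest torsion subsystem $t\cF$, and that $\cF/t\cF$ is torsion-free. The long exact homology sequence shows that
\begin{equation}\label{eq: fold}
\Ho_0(\cF)\rightarrow\Ho_0(\cF/t\cF)\ \mbox{ is bijective and }\ \Ho_1(\cF)\rightarrow\Ho_1(\cF/t\cF)\ \mbox{ is surjective.}
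\end{equation}
We do not claim that $\lambda_\cF$ is injective when $\cF$ is torsion-free. Nevertheless, such a system inherits the vanishing of top-dimensional homology from the constant systems. The point is to localise a subsystem of $\cF$ rather than $\cF$ itself.

\begin{lemma}\label{lemma: top}
If $\cF$ is torsion-free, then all face maps of $\cF$ are injective and $\Ho_2(\cF)=0$.
\end{lemma}

\begin{proof}
Suppose that $x\in\cF_\sigma$ satisfies $x|_\tau=0$, and let $\cE$ be the subsystem generated by $x$. The module $\Ho_0(\cE)$ is generated by $\lambda_\cE(x)=\lambda_\cE(x|_\tau)=0$. So $\cE$ is torsion, and $x=0$.

Now let $z=(x_\sigma)_\sigma\in C_2(\cF)$ be a cycle, and let $\cE$ be the subsystem generated by the elements $x_\sigma$. Then $z$ is also a cycle of $C_\ast(\cE)$. Its image $(\lambda_\cE(x_\sigma))_\sigma$ under the localisation map of $\cE$ is a $2$-cycle of the complex $C_\ast(X)\otimes_\Z\Ho_0(\cE)$. As $X$ is acyclic and has no $3$-simplices, this complex has no non-zero $2$-cycles. Therefore $\lambda_\cE(x_\sigma)=0$ for every $\sigma$. These elements generate $\Ho_0(\cE)$, so $\cE$ is torsion. We conclude that $\cE=0$ and $z=0$.
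\end{proof}

Next, we show that the localisation of a finite system can be reached through finite systems, without creating any new first homology on the way.

\begin{lemma}\label{lemma: exhaust}
Assume that $G$ is countable and that $X$ has countably many simplices. For every finite system $\cF$ there is a sequence of finite systems
\[ \cF=\cF^0\rightarrow\cF^1\rightarrow\cF^2\rightarrow\cdots \]
with the following properties.
\begin{enumerate}[(a)]
\item Each map is bijective on $\Ho_0$ and surjective on $\Ho_1$.
\item The system $\cF^j$ is torsion-free for all $j\geq1$.
\item All face maps of $\cF^\infty=\varinjlim\cF^j$ are bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cE$ be a finite system, let $\tau\subseteq\sigma$ be simplices and let $x\in\cE_\tau$. Define $\cE'$ to be the pushout of the inclusion $\cP^\tau\rightarrow\cP^\sigma$ and the morphism $\cP^\tau\rightarrow\cE$ determined by $x$. Then $\cE'$ is finite, and there is an exact sequence
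\[ 0\rightarrow\cE\rightarrow\cE'\rightarrow\cP^\sigma/\cP^\tau\rightarrow0. \]
By (\ref{eq: acyclic}), the map $\cE\rightarrow\cE'$ is an isomorphism on homology. By construction, $x$ lies in the image of the face map $\cE'_\sigma\rightarrow\cE'_\tau$. We say that $\cE'$ is obtained from $\cE$ by extending $x$ over $\sigma$.

We now construct the sequence recursively. Suppose that $\cF^0,\ldots,\cF^j$ have been defined. Since $G$ is countable, each $\cF^j_\tau$ is countably generated as a $k$-module. We can therefore list triples
\[ (\tau_{j,l},\sigma_{j,l},x_{j,l}),\qquad l=0,1,2,\ldots, \]
with $\tau_{j,l}\subseteq\sigma_{j,l}$ and $x_{j,l}\in\cF^j_{\tau_{j,l}}$, in such a way that for every pair $\tau\subseteq\sigma$ the elements $x$ for which $(\tau,\sigma,x)$ appears in the list generate $\cF^j_\tau$ over $k$. Starting from $\cF^j$, extend the image of $x_{i,l}$ over $\sigma_{i,l}$, successively for each of the finitely many pairs $(i,l)$ with $i,l\leq j$. Let $\cF^{j+1}$ be the quotient of the resulting system by its largest torsion subsystem.

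The system $\cF^{j+1}$ is finite and torsion-free, and (a) follows from (\ref{eq: fold}). By Lemma \ref{lemma: top}, the face maps of $\cF^j$ are injective for $j\geq1$, so the face maps of $\cF^\infty$ are injective as well. Every triple in every list is treated at some stage. Hence the image of $\cF^\infty_\sigma\rightarrow\cF^\infty_\tau$ contains the image of $\cF^j_\tau$ for all $j$, and this face map is surjective.
\end{proof}

\begin{remark}\rm
The hypotheses on $X$ have separate uses. Lemma \ref{lemma: local} needs $X$ to be simply connected, which is why an acyclic complex does not suffice. Lemma \ref{lemma: top} needs $X$ to be acyclic and concerns only the top degree. In dimension two, these lemmas together account for all the positive degrees.
\end{remark}

We turn to the localisation needed for Theorem C. Let $G$ be a locally indicable group and let $K$ be a field of characteristic zero. Fix a Conradian right-invariant order on $G$, and write $K((G))$ for the space of formal sums $\sum_{g\in G}a_gg$ with $a_g\in K$ and well-ordered support. The ring $K[G]$ acts on $K((G))$ by right multiplication. Let $D_K$ be the division closure of $K[G]$ in the ring of additive endomorphisms of $K((G))$, acting on the right. We use the following result, which combines \cite[Corollary 6.7]{JLA} with \cite[Theorem 8.1 and Corollary 8.3]{Grater}. See \cite[Section 2.3]{JL} for this formulation.

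\begin{theorem}[Jaikin-Zapirain--L\'opez-\'Alvarez, Gr\"ater]\label{thm: division}
The ring $D_K$ is a division ring, and $b_n^{(2)}(G)=\dim_{D_\Q}\Ho_n(G,D_\Q)$ for every $n\geq0$.
\end{theorem}

The idea of bounding the weak dimension of $D_K$ comes from \cite{JL}, where this is done for reducible complexes. Twisting by finite-dimensional representations was studied by Kielak and Sun \cite{KS}. In the top degree, the next lemma allows arbitrary modules.

\begin{lemma}\label{lemma: twist}
Let $G$ be a locally indicable group of cohomological dimension $n$ with $b_n^{(2)}(G)=0$. Then $\Tor_n^{K[G]}(D_K,M)=0$ for every $K[G]$-module $M$.
\end{lemma}

\begin{proof}
We have $\Tor_n^{K[G]}(D_K,M)\cong\Ho_n(G,D_K\otimes_KM)$, where $G$ acts on the right by $(d\otimes m)h=dh\otimes h^{-1}m$. The map $D_K\rightarrow K((G)):d\mapsto1\cdot d$ is right $K[G]$-linear, and it is injective because every non-zero $d$ is invertible. So $D_K\otimes_KM$ embeds in $K((G))\otimes_KM$.

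For each $\Q$-linear map $\mu:M\rightarrow\Q$, define
\[ \Phi_\mu:K((G))\otimes_KM\rightarrow\Q((G)):\Big(\sum_ga_gg\Big)\otimes m\mapsto\sum_g\mu(a_g\,gm)\,g. \]
The support of the right hand side is contained in that of $\sum_g a_gg$, so it is well-ordered. The map $\Phi_\mu$ is $G$-equivariant, since $(gh)(h^{-1}m)=gm$. Write an element of $K((G))\otimes_KM$ as a finite sum $\sum_i(\sum_ga_{i,g}g)\otimes m_i$, with the $m_i$ linearly independent over $K$. If every $\Phi_\mu$ kills this element, then $g\sum_ia_{i,g}m_i=0$ for all $g$, so all $a_{i,g}$ are zero. Together, the maps $\Phi_\mu$ therefore embed $D_K\otimes_KM$ in
\[ V=\prod_\mu\Q((G)). \]
The right action of $\Q[G]$ on $V$ extends to the division ring $D_\Q$. Hence $V$ is a direct sum of copies of $D_\Q$, and $\Ho_n(G,V)=0$ by Theorem \ref{thm: division}. Since $G$ has cohomological dimension $n$, the functor $\Ho_n(G,-)$ preserves injections. It follows that $\Ho_n(G,D_K\otimes_KM)=0$.
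\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem A]
Let $X$ be the complex on which $G$ acts, and write
\[ M=k[G]^a/\langle r_1,\ldots,r_b\rangle. \]

We first reduce to the countable case. Let $H$ be a finitely generated subgroup of $G$ such that all the $r_l$ lie in $k[H]^a$. Then $M$ is induced from a $k[H]$-module $M_0$, which is again of type $FP_2$. Start with the $H$-orbit of a vertex of $X$, and repeatedly adjoin $H$-orbits of edge paths joining the existing vertices and of null-homotopies of the existing edge loops. After countably many rounds we obtain a countable, $H$-invariant and simply connected subcomplex $X_0$ of $X$. As $X$ has no $3$-simplices, $\Ho_2(X_0)$ embeds in $\Ho_2(X)=0$, so $X_0$ is contractible. The rings $k[H_\sigma]$ are left Noetherian. If the theorem holds for the action of $H$ on $X_0$ and the module $M_0$, then inducing the resulting exact sequence up to $G$ proves it for $M$. So we may assume that $G$ and $X$ are countable.

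Next, we find a finite system $\cM$ with $\Ho_0(\cM)\cong M$. Fix a vertex $v$ and apply Lemma \ref{lemma: exhaust} to the direct sum $\cF$ of $a$ copies of $\cP^v$. All the modules $\Ho_0(\cF^j)$ and $\Ho_0(\cF^\infty)$ are identified with $\Ho_0(\cF)=k[G]^a$. By Lemma \ref{lemma: local}, the localisation map $\cF^\infty_v\rightarrow k[G]^a$ is bijective. Hence there are an index $j$ and elements $y_1,\ldots,y_b\in\cF^j_v$ such that $\lambda_{\cF^j}(y_l)=r_l$ for all $l$. Let $\cE$ be the subsystem of $\cF^j$ generated by these elements, and put $\cM=\cF^j/\cE$. This system is finite. The image of $\Ho_0(\cE)$ in $\Ho_0(\cF^j)$ is generated by $r_1,\ldots,r_b$, so $\Ho_0(\cM)\cong M$ by right exactness.

Now apply Lemma \ref{lemma: exhaust} a second time, to $\cM$. We obtain finite systems $\cM^j$ with $\Ho_0(\cM^j)\cong M$, connected by maps that are surjective on $\Ho_1$. By Lemma \ref{lemma: local} we have $\Ho_1(\cM^\infty)=0$. Since the rings $k[G_\sigma]$ are left Noetherian, the chain modules of a finite system are of type $FP_\infty$. As $M$ is of type $FP_2$, Lemma \ref{lemma: limit} provides an index $j\geq1$ with $\Ho_1(\cM^j)=0$. The system $\cM^j$ is torsion-free, so Lemma \ref{lemma: top} gives $\Ho_2(\cM^j)=0$ as well. Therefore
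\[ 0\rightarrow C_2(\cM^j)\rightarrow C_1(\cM^j)\rightarrow C_0(\cM^j)\rightarrow M\rightarrow0 \]
is exact, and its terms have the required form because $\cM^j$ is finite. Two applications of (ii) show that $M$ is of type $FP_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem B and Corollary 2]
Let $G$ act admissibly on a contractible simplicial complex $X$ of dimension at most two, and let $k$ be a ring such that all the rings $k[G_\sigma]$ are regular. We claim that the induction map
\begin{equation}\label{eq: induction}
\bigoplus_\sigma K_0(k[G_\sigma])\rightarrow K_0(k[G])
\end{equation}
is surjective and that $K_{-i}(k[G])=0$ for all $i\geq1$.

A finitely generated projective $k[G]$-module $P$ is of type $FP_2$, so Theorem A gives an exact sequence $0\rightarrow C_2\rightarrow C_1\rightarrow C_0\rightarrow P\rightarrow0$. Every finitely generated $k[G_\sigma]$-module is of type $FP$. Hence each $C_i$ is of type $FP$ and its class lies in the image of (\ref{eq: induction}). The same is then true of
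\[ [P]=[C_0]-[C_1]+[C_2], \]
which proves surjectivity.

For the negative $K$-groups we use the following facts from \cite[Chapter XII]{Bass}. If $S$ is a regular ring, then $S[t,t^{-1}]$ is regular and $K_0(S)\rightarrow K_0(S[t,t^{-1}])$ is an isomorphism. For any ring $R$ and any $i\geq1$, the group $K_{-i}(R)$ is the cokernel of
\[ K_{1-i}(R[t])\oplus K_{1-i}(R[t^{-1}])\rightarrow K_{1-i}(R[t,t^{-1}]). \]
Put $R=k[G]$. The hypotheses of the claim remain valid when $k$ is replaced by $k[t,t^{-1}]$. So $K_0(R[t,t^{-1}])$ is generated by the images of the groups $K_0(k[G_\sigma][t,t^{-1}])\cong K_0(k[G_\sigma])$. It follows that $K_0(R)\rightarrow K_0(R[t,t^{-1}])$ is surjective, and hence that $K_{-1}(R)=0$. For $i\geq2$, the group $K_{-i}(R)$ is a quotient of $K_{1-i}(R[t,t^{-1}])$, which vanishes by induction on $i$, applied to the coefficient ring $k[t,t^{-1}]$. This proves the claim.

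Corollary 2 follows, because the group algebra of a finite group over a field of characteristic zero is semisimple.

In the situation of Theorem B, the group $G$ has a classifying space that is a simplicial complex of dimension at most two (see \cite[Theorem 2C.5]{Hatcher}). It acts freely on the universal cover, so the claim shows that the negative $K$-groups of $k[G]$ vanish and that $K_0(k)\rightarrow K_0(k[G])$ is surjective. The augmentation $k[G]\rightarrow k$ induces a left inverse to this map, which is therefore an isomorphism. For $k=\Z$ we get $\widetilde{K}_0(\Z[G])=0$.
\end{proof}

\begin{proof}[Proof of Corollary 1]
The finiteness obstruction of a finitely dominated connected complex with fundamental group $G$ lies in $\widetilde{K}_0(\Z[G])$, so the first statement follows from Theorem B and \cite{Wall}. If $G$ is of type $FP_2$, then it is of type $FP$ because its cohomological dimension is at most two, and Theorem B shows that it is of type $FL$. A finitely presented group of type $FL$ has a finite classifying space by \cite[VIII.7.1]{Brown}.
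\end{proof}

\begin{proof}[Proof of Corollary 3]
A subgroup $H$ of $G$ acts on the same complex, again with polycyclic-by-finite stabilisers. The integral group rings of these stabilisers are Noetherian by a theorem of Hall \cite{Hall}. Now apply Theorem A to the trivial $\Z[H]$-module $\Z$.
\end{proof}

It remains to prove the statement about coherence.

\begin{proof}[Proof of Theorem C]
Let $M$ be a $K[G]$-module of type $FP_{n-1}$, and choose an exact sequence
\[ 0\rightarrow P\rightarrow F_{n-1}\rightarrow\cdots\rightarrow F_0\rightarrow M\rightarrow0 \]
in which the $F_i$ are finitely generated and free. Tensoring a projective $\Z[G]$-resolution of $\Z$ of length $n$ with $M$ shows that $M$ has projective dimension at most $n$. So $P$ is projective. The kernel of
\[ D_K\otimes_{K[G]}P\rightarrow D_K\otimes_{K[G]}F_{n-1} \]
is $\Tor_n^{K[G]}(D_K,M)$, which is zero by Lemma \ref{lemma: twist}. Thus $D_K\otimes_{K[G]}P$ is finite-dimensional, and $P$ is finitely generated by Lemma \ref{lemma: rank}. This shows that $M$ is of type $FP$.

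Suppose that $n=2$ and let $J$ be a finitely generated left ideal of $K[G]$. The module $K[G]/J$ is of type $FP_1$, hence of type $FP$, and so $J$ is finitely presented by (i). Therefore $K[G]$ is left coherent. It is also right coherent, being isomorphic to its opposite ring. Finally, if $G$ has geometric dimension two, then all finitely generated projective $K[G]$-modules are stably free by Theorem B, so every module of type $FP$ is of type $FL$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} A. Bartels and W. L\"uck, \emph{The Borel conjecture for hyperbolic and CAT(0)-groups}, Ann. of Math. (2) 175 (2012), 631--689.

\bibitem{BLR} A. Bartels, W. L\"uck and H. Reich, \emph{The $K$-theoretic Farrell--Jones conjecture for hyperbolic groups}, Invent. Math. 172 (2008), 29--70.

\bibitem{BassFree} H. Bass, \emph{Projective modules over free groups are free}, J. Algebra 1 (1964), 367--373.

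\bibitem{Bass} H. Bass, \emph{Algebraic $K$-theory}, W. A. Benjamin, New York, 1968.

\bibitem{Bieri} R. Bieri, \emph{Homological dimension of discrete groups}, second edition, Queen Mary College Mathematics Notes, London, 1981.

\bibitem{Brown} K. S. Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem{CM} D. J. Collins and C. F. Miller III, \emph{The word problem in groups of cohomological dimension 2}, in: Groups St. Andrews 1997 in Bath I, London Math. Soc. Lecture Note Ser. 260, 1999, 211--218.

\bibitem{Degrijse} D. Degrijse, \emph{Amenable groups of finite cohomological dimension and the zero divisor conjecture}, arXiv preprint, September 2016.

\bibitem{Eckmann} B. Eckmann, \emph{Cyclic homology of groups and the Bass conjecture}, Comment. Math. Helv. 61 (1986), 193--202.

\bibitem{FLS} S. P. Fisher, M. Linton and P. S\'anchez-Peralta, \emph{Coherent RFRS groups}, arXiv:2603.16763.

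\bibitem{Gersten} S. M. Gersten, \emph{Subgroups of word hyperbolic groups in dimension 2}, J. London Math. Soc. (2) 54 (1996), 261--283.

\bibitem{Grater} J. Gr\"ater, \emph{Free division rings of fractions of crossed products of groups with Conradian left-orders}, Forum Math. 32 (2020), 739--772.

\bibitem{Hall} P. Hall, \emph{Finiteness conditions for soluble groups}, Proc. London Math. Soc. (3) 4 (1954), 419--436.

\bibitem{Hatcher} A. Hatcher, \emph{Algebraic topology}, Cambridge University Press, 2002.

\bibitem{Howie} J. Howie, \emph{On pairs of 2-complexes and systems of equations over groups}, J. Reine Angew. Math. 324 (1981), 165--174.

\bibitem{JL} A. Jaikin-Zapirain and M. Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. (2) 201 (2025); arXiv:2303.05976.

\bibitem{JLA} A. Jaikin-Zapirain and D. L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. 376 (2020), 1741--1793.

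\bibitem{KS} D. Kielak and B. Sun, \emph{Agrarian and $\ell^2$-Betti numbers of locally indicable groups, with a twist}, Math. Ann. 390 (2024).

\bibitem{LR} W. L\"uck and H. Reich, \emph{The Baum--Connes and the Farrell--Jones conjectures in $K$- and $L$-theory}, in: Handbook of $K$-theory, Springer, 2005, 703--842.

\bibitem{Moody} J. A. Moody, \emph{Brauer induction for $G_0$ of certain infinite groups}, J. Algebra 122 (1989), 1--14.

\bibitem{OAIEG} OpenAI, \emph{A finitely generated counterexample to the Eilenberg--Ganea conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem{OAIBass} OpenAI, \emph{The Bass trace conjecture and the characteristic-zero Kaplansky idempotent conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem{Sapir} M. Sapir, \emph{A Higman embedding preserving asphericity}, J. Amer. Math. Soc. 27 (2014), 1--42.

\bibitem{SS} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. Inst. Hautes \'Etudes Sci. 85 (1997), 97--191.

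\bibitem{Stallings} J. R. Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983), 551--565.

\bibitem{Wald} F. Waldhausen, \emph{Algebraic $K$-theory of generalized free products}, Ann. of Math. (2) 108 (1978), 135--256.

\bibitem{Wall} C. T. C. Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. (2) 81 (1965), 56--69.

\end{thebibliography}

\end{document}
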